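\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mumu}{{\boldsymbol{\mu}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\def\le{\leqslant}
\def\ge{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{$p$-subgroups in Cremona groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

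\begin{abstract}
Let $G$ be a finite $p$-group of birational selfmaps of a rationally
connected variety of dimension~$n$. We show that $G$ contains an abelian
subgroup with at most $n$ generators whose index is at most
$p^{C\lfloor n/(p-1)\rfloor}$, where $C$ is an absolute constant.
There is no restriction on $p$ or~$n$, and the bound is optimal up to the
value of~$C$. For $3$-groups acting on threefolds we find the exact bound,
which is~$9$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $\Bbbk$ of characteristic zero.
Finite subgroups of the Cremona group $\Cr_n(\Bbbk)=\Bir(\PP^n)$ are
close to being abelian. Indeed, by \cite{PS16} and~\cite{Birkar}, a finite
group acting birationally on a rationally connected variety of
dimension~$n$ has an abelian subgroup whose index is bounded in terms
of~$n$. That argument does not tell how large the index can be.
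For $p$-groups in dimension three, Yu.~Prokhorov and C.~Shramov obtained
the following.

\begin{theorem}[{\cite[Theorem~1.5]{PS18}}]\label{theorem:PS}
If $p\ge 17$, then every $p$-group of birational selfmaps of a rationally
connected threefold is abelian and has at most three generators.
\end{theorem}

Using a fixed point theorem of O.~Haution~\cite{Haution19}, J.~Xu found the
exact range of primes where this conclusion holds.

\begin{theorem}[{\cite[Theorem~2.2]{Xu}}]\label{theorem:Xu}
If $p>n+1$, then every $p$-group of birational selfmaps of a rationally
connected variety of dimension $n$ is abelian and has at most $n$ generators.
\end{theorem}

For the remaining primes, \emph{abelian} groups are controlled by a theorem
of J.~Koll\'ar and Z.~Zhuang. We write $\nu_p$ for the $p$-adic valuation.

\begin{theorem}[{\cite[Proposition~8]{KZ}}]\label{theorem:KZ}
Let $X$ be a smooth projective variety of dimension $n$ with
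$\chi(\OO_X)\neq 0$. Put
\begin{equation}\label{eq:m-e}
m=\left\lfloor \frac{n}{p-1}\right\rfloor,\qquad e=\nu_p\big(\chi(\OO_X)\big).
\end{equation}
Then an abelian $p$-group acting on $X$ has a subgroup of index at
most~$p^{m+e}$ that fixes a point.
\end{theorem}

This also bounds the number of generators of a non-abelian $p$-group acting
on a rationally connected variety, see~\cite{Loginov}. Much less is known
about the index of an abelian subgroup. For threefolds one has the bound
$10368$ of~\cite{PS17}. In arbitrary dimension, a recent theorem of
Haution~\cite{Haution26} embeds the group into $\GL_{np^m}(\Bbbk)$, which
gives a bound that is doubly exponential in $n$ for a fixed~$p$.

Our main result determines the order of magnitude of the logarithm of this
index, for all primes and in all dimensions.

\begin{theorem}\label{theorem:main}
There is an absolute constant $C$ with the following property.
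Let $X$ be a rationally connected variety of dimension~$n$, let $p$ be any
prime, and put $m=\lfloor n/(p-1)\rfloor$. Then every $p$-subgroup
$G\subset\Bir(X)$ contains
\begin{itemize}
\item[(i)] a normal abelian subgroup of index at most $p^{Cm}$;
\item[(ii)] an abelian subgroup with at most $n$ generators and of index
at most~$p^{Cm}$.
\end{itemize}
\end{theorem}

The case $m=0$ is Theorem~\ref{theorem:Xu}, which contains
Theorem~\ref{theorem:PS}. For every $n$ and $p$ there are examples where
all abelian subgroups have index at least~$p^m$, so only the constant $C$ can
be improved. Since $p^m\le 2^n$, the index is at most exponential in the
dimension, uniformly in~$p$, as it is for $p$-subgroups of $\GL_n(\Bbbk)$.

The proof uses rational connectedness only through the equality
$\chi(\OO_X)=1$. In fact it removes the commutativity assumption from
Theorem~\ref{theorem:KZ}.

\begin{theorem}\label{theorem:fixed-point}
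There is an absolute constant $C$ with the following property.
Let $X$, $m$, and $e$ be as in Theorem~\textup{\ref{theorem:KZ}}.
Then every $p$-subgroup of $\Aut(X)$ has an abelian subgroup of index at most
$p^{C(m+e)}$ that fixes a point of~$X$.
\end{theorem}

In the first range not covered by Theorem~\ref{theorem:Xu} we get exact
bounds.

\begin{proposition}\label{proposition:m-1}
In the notation of Theorem~\textup{\ref{theorem:main}}, suppose that $m=1$.
Then $G$ has an abelian subgroup of index at most~$p$, and an abelian subgroup
with at most $n$ generators of index at most~$p^2$. Both bounds are sharp
for odd~$p$.
\end{proposition}

For threefolds, Theorem~\ref{theorem:PS} extends to all primes as follows.

\begin{proposition}\label{proposition:threefolds}
A $p$-group of birational selfmaps of a rationally connected threefold
has an abelian subgroup with at most three generators whose index is at most
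\[
\begin{cases}
2^{10}&\text{if $p=2$,}\\
9&\text{if $p=3$,}\\
1&\text{if $p\ge 5$.}
\end{cases}
\]
For $p=3$ the bound is attained by a subgroup of $\Cr_3(\Bbbk)$.
\end{proposition}

We do not claim that $2^{10}$ is sharp. The constant $C$ given by our proof
is computable but enormous; Proposition~\ref{proposition:explicit} provides a
bound with small constants at the cost of a factor $\log m$ in the exponent.
We leave the following open.

\begin{question}
What is the smallest possible $C$ in Theorem~\textup{\ref{theorem:main}}?
\end{question}

The geometric part of the proof shows that metabelian sections of $G$ have
only small irreducible representations. As in \cite{Haution19}, \cite{Xu},
and~\cite{KZ}, it rests on Chern numbers and on the denominators of the Todd
class. To pass to $G$ itself we need the fact that every $p$-group has a large
normal metabelian subgroup (Theorem~\ref{theorem:metabelian}). Problems of
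this kind go back to L.~Pyber~\cite{Pyber}. Here that statement is only a
tool, and we prove it in full for want of a published reference.

\smallskip
The paper is arranged as follows. Lower bounds are given
in~\S\ref{section:examples}. In~\S\ref{section:representations} we gather
what we need on characters and modules. In~\S\ref{section:filtrations} we
attach to a $p$-group an optimal filtration, and
in~\S\ref{section:metabelian} we use it to find large metabelian subgroups.
The geometric input is in~\S\ref{section:sheaves}. The results stated above
are proved in~\S\ref{section:proof}.

Varieties are irreducible and projective, and $p$-groups are finite.
The cyclic group of order $p$ is denoted by~$\mumu_p$. For $p$-groups
$H\subset G$ we put $\ell(G)=\log_p|G|$ and $\ell(G:H)=\log_p[G:H]$.
A \emph{section} of a group is a quotient of a subgroup, and
\emph{metabelian} means of derived length at most~$2$. We often use that
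a finite group acting faithfully on a smooth variety acts faithfully on the
tangent space at any fixed point.

\section{Examples}\label{section:examples}

The lower bounds come from Fermat hypersurfaces, whose diagonal symmetries
were used for a similar purpose in \cite{Xu} and~\cite{KZ}.

\begin{example}\label{example:Fermat}
Let $F\subset\PP^p$ be given by $x_0^p+\ldots+x_p^p=0$. This is a smooth Fano
variety of dimension $p-1$, so it is rationally connected. The non-abelian
group $\Gamma=\mumu_p^p\rtimes\mumu_p$ acts faithfully on $F$ by rescaling and
cyclically permuting $x_1,\ldots,x_p$. Write $n=m(p-1)+t$ with $0\le t<p-1$,
and put
\[
X=F^m\times(\PP^1)^t,\qquad G=\Gamma^m\times\mumu_p^t.
\]
An abelian subgroup of $G$ projects to a proper subgroup of each
factor~$\Gamma$. Hence its index is at least~$p^m$.
\end{example}

\begin{example}\label{example:odd}
In Example~\ref{example:Fermat}, let $p$ be odd. An element of
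$\Gamma\setminus\mumu_p^p$ has centralizer of order~$p^2$. Thus an abelian
subgroup of $\Gamma$ with at most $p-1$ generators has order at most~$p^{p-1}$.
This applies to the stabilizer of a point of~$F$, which is a $p$-subgroup of
$\GL_{p-1}(\Bbbk)$. So all orbits of $G$ on $X$ have length at least~$p^{2m}$,
and $C\ge 2$ in Theorem~\ref{theorem:fixed-point}.

Suppose in addition that $m=1$, so that $|G|=p^{n+2}$. An abelian subgroup
of $G$ either lies in $\mumu_p^{p+t}$ or has order at most $p^{2+t}\le p^n$.
If it has at most $n$ generators, its index is therefore at least~$p^2$.
For $p=n=3$ the variety $X$ is the product of a cubic surface and a line,
and so it is rational.
\end{example}

\section{Representations}\label{section:representations}

Denote by $b(G)$ the largest degree of an irreducible character of~$G$.
We rely on two classical theorems.

\begin{theorem}[{Isaacs--Passman \cite{IP}; see
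\cite[Theorem~12.26]{Isaacs76}}]\label{theorem:IP}
A $p$-group $G$ has an abelian subgroup of index at most $b(G)^4$.
\end{theorem}

\begin{theorem}[{Chermak--Delgado; see \cite[Theorem~1.41]{Isaacs08}}]
\label{theorem:CD}
A finite group with an abelian subgroup of index $i$ has a characteristic
abelian subgroup of index at most~$i^2$.
\end{theorem}

\begin{corollary}\label{corollary:derived-length}
Let $G$ be a $p$-group of derived length at most~$d$, where $d\ge 1$.
Suppose that $b(S)\le p^k$ for every metabelian section $S$ of~$G$.
Then $G$ has an abelian subgroup of index at most $p^{4k(d-1)}$, and a
characteristic abelian subgroup of index at most $p^{8k(d-1)}$.
\end{corollary}
\begin{proof}
If $d\ge 2$, the preimage of an abelian subgroup of $G/G''$ has derived length
at most $d-1$. Apply Theorems~\ref{theorem:IP} and~\ref{theorem:CD} to $G/G''$
and use induction on~$d$.
\end{proof}

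The next two lemmas are standard character theory.

\begin{lemma}\label{lemma:same-degree}
All faithful irreducible characters of a finite metabelian group $S$ have the
same degree.
\end{lemma}
\begin{proof}
Let $A$ be maximal among the abelian subgroups containing~$S'$. Then $A$ is
normal and equals its centralizer. Let $\theta$ be a faithful irreducible
character, and let $\lambda$ be a linear constituent of $\theta|_A$. If $g$
fixes~$\lambda$, then it fixes all conjugates of~$\lambda$, because $S/A$ is
abelian. In this case $[g,A]\subset\ker\theta=1$, so that $g\in A$. Hence
$\theta$ is induced from~$\lambda$, and $\theta(1)=[S:A]$.
\end{proof}

\begin{lemma}\label{lemma:polarization}
Let $T$ be a normal subgroup of a $p$-group~$G$. Then there is a subgroup
$H\subset G$ with $[G:H]\le |T|$ and $[T:T\cap H]\ge b(T)$.
\end{lemma}
\begin{proof}
Fix an irreducible character $\theta$ of $T$ of degree $b(T)$. Consider
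triples $(H,L,\lambda)$, where $L\subset H\cap T$ is normal in~$H$, one has
$[G:H]\le|L|$, and $\lambda$ is an $H$-invariant linear constituent of
$\theta|_L$. An example is $(G,1,1)$. Choose a triple with $|L|$ maximal.

Suppose that $L\neq H\cap T$. Take $L_1/L\subset (H\cap T)/L$ of order $p$ and
central in $H/L$. The group $L_1/\ker\lambda$ is abelian, so $\lambda$ has $p$
extensions to~$L_1$, and one of them, say~$\lambda_1$, occurs in
$\theta|_{L_1}$. Its stabilizer $H_1\subset H$ contains $L_1$ and has index at
most~$p$. The triple $(H_1,L_1,\lambda_1)$ contradicts our choice. Thus
$L=H\cap T$, and $\theta(1)\le[T:L]$ by Frobenius reciprocity.
\end{proof}

From now on a \emph{module} over a $p$-group $\Gamma$ is a finite abelian
$p$-group~$M$, written additively, with an action of~$\Gamma$. For a subgroup
$P\subset\Gamma$, let $[M,P]$ be the subgroup generated by all $gx-x$ with
$g\in P$ and $x\in M$. The \emph{depth} of $P$ on $M$ is the least $r$ such
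that $[M,P,\ldots,P]=0$, where $P$ is repeated $r$ times.

\begin{lemma}\label{lemma:quadratic}
Let $P$ be a normal subgroup of $\Gamma$ of depth at most $2$ on a
$\Gamma$-module~$M$. Suppose that all orbits of $P$ on $M$ have length at
most~$p^t$. Then there is a subgroup $Q\subset P$, normal in~$\Gamma$, with
\[
\ell(P:Q)+\ell([M,Q])\le 4t.
\]
\end{lemma}
\begin{proof}
The image $\bar P$ of $P$ in $\Aut(M)$ is abelian. For a subgroup
$Q\subset\bar P$ put $\varphi(Q)=\ell(\bar P:Q)+\ell([M,Q])$. Let $M^\vee$ be
the character group of~$M$. The irreducible character degrees of
$M^\vee\rtimes\bar P$ are the lengths of the orbits on~$M$. By
Theorem~\ref{theorem:IP} this group has an abelian subgroup $A$ of index at
most~$p^{4t}$. If $Q$ is the image of $A$ in~$\bar P$, then the characters in
$A\cap M^\vee$ are trivial on $[M,Q]$. Hence $\varphi(Q)\le 4t$.

One has $\varphi(Q_1\cap Q_2)+\varphi(Q_1Q_2)\le\varphi(Q_1)+\varphi(Q_2)$.
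So there is a unique largest subgroup on which $\varphi$ is minimal. Its
preimage in $P$ is normal in~$\Gamma$.
\end{proof}

The use of square-zero ideals in the following lemma is in the spirit
of~\cite{HPPS}.

\begin{lemma}\label{lemma:halving}
Let $M$ be a $\Gamma$-module, and let $B$ be a normal subgroup of $\Gamma$
whose image in $\Aut(M)$ is abelian. Then the module $M$ has a subquotient
$M_1$ with $\ell(M_1)\le\ell(M)/2$ such that every subgroup of $B$ of depth at
most $r\ge 1$ on $M_1$ has depth at most $3r$ on~$M$.
\end{lemma}
\begin{proof}
Let $R\subset\End(M)$ be the commutative ring generated by the image of~$B$,
and let $J$ be the nilpotent ideal generated by the elements $g-1$, $g\in B$.
Choose $I\subset J$ maximal among the $\Gamma$-invariant ideals with $I^2=0$.
Let $M_1$ be the smaller of the modules $IM$ and $M/IM$, and let
$\mathfrak a$ be its annihilator in~$J$. We claim that $\mathfrak a^3=0$.

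If $M_1=M/IM$, then $\mathfrak a^2M\subset I\mathfrak aM\subset I^2M=0$.
If $M_1=IM$, then $\mathfrak aI=0$. Let $k$ be minimal with
$\mathfrak a^k=0$, and suppose that $k\ge 4$. Then $I+\mathfrak a^{k-2}$ is an
invariant ideal with zero square. So $\mathfrak a^{k-2}\subset I$ and
$\mathfrak a^{k-1}=0$, a contradiction.

Now let $Q\subset B$ have depth at most $r$ on~$M_1$, and let $\mathfrak q$ be
the ideal generated by the elements $g-1$, $g\in Q$. Then
$\mathfrak q^r\subset\mathfrak a$, so that $\mathfrak q^{3r}=0$.
\end{proof}

\section{Filtrations}\label{section:filtrations}

The construction of this section is modelled on Kempf's optimal destabilizing
flags~\cite{Kempf}.

A \emph{filtration} of a $p$-group $G$ is a function $w\colon G\to[0,\infty]$,
infinite exactly at the identity, such that
\[
w(gh^{-1})\ge\min\{w(g),w(h)\},\qquad w([g,h])\ge w(g)+w(h).
\]
Its \emph{levels} $G_t=\{w\ge t\}$ and $G_{t+}=\{w>t\}$ are normal subgroups.
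The \emph{weights} of $w$ form a multiset of size $\ell(G)$ in which $t$ has
multiplicity $\ell(G_t:G_{t+})$. Put
\[
f(t)=2t-t^2=1-(t-1)^2,\qquad \Phi(w)=\sum f(t),
\]
where the sum is over the weights. Filtrations form a non-empty closed subset
of $\mathbb R^{G\setminus\{1\}}$, on which $\Phi$ is continuous and tends to
$-\infty$ at infinity. So $\Phi$ has a maximum, which we denote by $V(G)$.
A filtration with $\Phi(w)=V(G)$ is called \emph{optimal}.

Clearly $0\le V(G)\le\ell(G)$. Giving weight $1$ to an abelian direct
factor~$A$, we get
\begin{equation}\label{eq:product}
V(G\times A)\ge V(G)+\ell(A).
\end{equation}
The weights of the restriction of $w$ to a subgroup $H$ form a submultiset of
the weights of~$w$. Since $f\le 1$, this gives
\begin{equation}\label{eq:Lipschitz}
V(H)\ge V(G)-\ell(G:H).
\end{equation}

\begin{lemma}\label{lemma:convexity}
Let $w$ be an optimal filtration of $G$ with levels~$G_s$, and let $u$ be any
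filtration of $G$ with levels~$H_t$. Then for $a>b\ge 0$ one has
\[
\ell(G_{a+}:G_{a+}\cap H_{b+})\le\frac{2\big(V(G)-\Phi(u)\big)}{(a-b)^2}.
\]
In particular, the optimal filtration is unique.
\end{lemma}
\begin{proof}
For $s,t\ge 0$ put
\[
\mu(s,t)=\ell\big(G_s\cap H_t:(G_{s+}\cap H_t)(G_s\cap H_{t+})\big).
\]
Two chains in the modular lattice of normal subgroups generate a distributive
lattice. Therefore, if a set $\Sigma$ of pairs $(s,t)$ is closed under
increasing the coordinates, then
\[
\ell\Big(\prod_{(s,t)\in\Sigma}(G_s\cap H_t)\Big)=\sum_{(s,t)\in\Sigma}\mu(s,t).
\]
Thus the weights of $w$ and $u$ are the numbers $s$ and~$t$, respectively,
counted with multiplicities $\mu(s,t)$. The subgroups
$K_r=\prod_{s+t\ge 2r}(G_s\cap H_t)$ satisfy $[K_r,K_{r'}]\subset K_{r+r'}$.
They are the levels of a filtration whose weights are the numbers $(s+t)/2$
with multiplicities $\mu(s,t)$. Evaluating $\Phi$ on it, we obtain
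\[
V(G)\ge\frac{V(G)+\Phi(u)}{2}+\frac14\sum\mu(s,t)(s-t)^2.
\]
This implies the required inequality, whose left hand side is the sum of
$\mu(s,t)$ over $s>a$ and $t\le b$. If $u$ is also optimal, the inequality
gives $w\le u$, and $w=u$ by symmetry.
\end{proof}

The commutator pairing in the next proof adapts an argument of
J.~Thompson~\cite{Thompson} on subgroups with largest abelianization.

\begin{lemma}\label{lemma:monotone}
Let $G$ be a $p$-group.
\begin{itemize}
\item[(i)] All weights of the optimal filtration of $G$ are at most~$2$.
\item[(ii)] One has $V(S)\le V(G)$ for every section $S$ of~$G$.
In particular, $\ell(A)\le V(G)$ for every abelian section~$A$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H$ be normal in~$G$. Its optimal filtration is unique, and hence
invariant under conjugation by~$G$. Extending it by zero we get a filtration
of~$G$, so $V(H)\le V(G)$. All subgroups of $G$ are subnormal, so this
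inequality holds for all of them.

It remains to prove~(i), and to show that $V(G/Z)\le V(G)$ for every central
subgroup $Z$ of order~$p$. We do both by induction on~$|G|$. Let $w$ be the
optimal filtration of $G/Z$. We regard it as a function on~$G$, and denote by
$G_t$ the preimages of its levels. By induction $G_t=Z$ for $t>2$.

We claim that $[g,h]=1$ whenever $w(g)+w(h)>2$. Otherwise, let $W>2$ be the
largest value of $w(g)+w(h)$ on a non-commuting pair. For every real $s$ the
commutator is a bimultiplicative pairing
\[
G_s\times G_{W-s}\to Z.
\]
Its left kernel $R_s$ is a normal subgroup of $G$ containing~$G_{s+}$, and its
right kernel is $R_{W-s}$. So the numbers $n_s=\ell(G_s:R_s)$ satisfy
$n_s=n_{W-s}$. They are not all zero, and they vanish for $s<W-2$. The three
subgroups lemma, applied to $R_s$, $R_t$, and $G_{W-s-t}$, gives
$[R_s,R_t]\subset R_{s+t}$.

Take a small $\varepsilon>0$, and define a function $u$ on $G/Z$ by
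subtracting $\varepsilon$ from $w$ on each set $G_s\setminus R_s$. It is
non-negative, and its levels are subgroups. If $w$ was lowered at $g$ or
at~$h$, then
\[
u([g,h])\ge w(g)+w(h)-\varepsilon\ge u(g)+u(h).
\]
If it was lowered at neither, then $u([g,h])\ge u(g)+u(h)$ because
$[R_s,R_t]\subset R_{s+t}$. Thus $u$ is a filtration. Since $n_s=n_{W-s}$,
we have
\[
\Phi(u)-\Phi(w)=\sum_s n_s\big(2\varepsilon(s-1)-\varepsilon^2\big)
=\varepsilon(W-2-\varepsilon)\sum_s n_s>0.
\]
This contradiction proves the claim.

By the claim, assigning the value $2$ to $Z\setminus\{1\}$ turns $w$ into a
filtration of~$G$. As $f(2)=0$, we get $V(G)\ge V(G/Z)$.

Finally, let $t$ be the largest weight of the optimal filtration of~$G$, and
choose $Z$ inside the corresponding level. The filtration induced on $G/Z$ has
the same weights with one copy of $t$ removed. Hence
$V(G)\le V(G/Z)+f(t)\le V(G)+f(t)$, so that $t\le 2$.
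\end{proof}

\begin{corollary}\label{corollary:bottom}
A $p$-group $G$ has a normal metabelian subgroup $N$ with
$V(G)/6\le\ell(N)\le 2V(G)$.
\end{corollary}
\begin{proof}
Let $w$ be the optimal filtration, and put $N=\{w>1/2\}$. By
Lemma~\ref{lemma:monotone} one has $N''=1$ and $\ell(N)\le 2V(G)$. Positive
multiples of $w$ are filtrations, so optimality gives
$\sum t=\sum t^2=V(G)$, where the sums are over the weights. Since all weights
lie in $[0,2]$, we get $V(G)/2=\sum t(t-1/2)\le 3\ell(N)$.
\end{proof}

The following lemma is our source of strict increase for~$V$.

\begin{lemma}\label{lemma:doubling}
Let $P$ be a normal subgroup of a $p$-group~$\Gamma$, and let $P\to U$ be a
$\Gamma$-equivariant homomorphism onto a $\Gamma$-module~$U$. Then
\[
V(\Gamma\ltimes U)\ge V(\Gamma)+\tfrac38\,\ell(U).
\]
\end{lemma}
\begin{proof}
Let $\Gamma_t$ be the levels of the optimal filtration, and let $U_t$ be the
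image of $P\cap\Gamma_t$. Then $[U_t,\Gamma_s]\subset U_{s+t}$, and the weights
of this filtration of $U$ lie in $[0,2]$. Let $M$ be the larger of the modules
$U/U_{1+}$ and~$U_{1+}$. Shift its filtration by $1/2$ in the first case and by
$-1/2$ in the second. We obtain submodules $M_t$ with
$[M_t,\Gamma_s]\subset M_{s+t}$ and with weights in $[1/2,3/2]$, where
$f\ge 3/4$. The subgroups $\Gamma_t\ltimes M_t$ are the levels of a filtration
of $\Gamma\ltimes M$. Hence
\[
V(\Gamma\ltimes U)\ge V(\Gamma\ltimes M)\ge V(\Gamma)+\tfrac34\,\ell(M)
\ge V(\Gamma)+\tfrac38\,\ell(U).\qedhere
\]
\end{proof}

\section{Metabelian subgroups}\label{section:metabelian}

In this section we show that $V(G)$ is at least a fixed fraction of~$\ell(G)$.
Lemma~\ref{lemma:monotone} will be used without further mention.

\begin{lemma}\label{lemma:bounded-depth}
For every $\varepsilon>0$ there is an integer $r(\varepsilon)$ with the
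following property. Let $\Gamma$ be a $p$-group, let $N$ be a $\Gamma$-module,
and let $v\ge\max\{V(\Gamma),\ell(N)\}$. Then $\Gamma$ has a normal subgroup
$P$ of depth at most $r(\varepsilon)$ on $N$ with
$V(P)\ge V(\Gamma)-\varepsilon v$.
\end{lemma}
\begin{proof}
Choose positive integers $k$ and $s$ such that, for $\delta=2^{1-k}$, one has
\[
4\delta\le\varepsilon/2,\qquad 8k\delta^{-2}2^{-s}\le\varepsilon/2.
\]
Let $w$ be the optimal filtration of~$\Gamma$, and put $T_j=\{w>2^{1-j}\}$.
Then $T_0=1$, and the quotients $T_{j+1}/T_j$ are abelian. So at most $v$
weights lie in $(2^{-j},2^{1-j}]$, and each of them contributes at most
$2^{2-j}$ to $\Phi(w)$. Summing over $j\ge k$ and restricting $w$ to~$T_k$,
we get
\begin{equation}\label{eq:tail}
V(T_k)\ge V(\Gamma)-4\delta v.
\end{equation}

Put $q=3^s\cdot 4/\delta$. We construct normal subgroups
$T_k=P_0\supset\ldots\supset P_k$ of $\Gamma$ such that
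\[
\ell(P_j:P_{j+1})\le 8\delta^{-2}2^{-s}v,
\]
and $P_j\cap T_j$ has depth at most $q^j$ on~$N$.

Suppose that $P_j$ is constructed. Then $N$ has a series of
$\Gamma$-submodules with at most $q^j$ factors, on each of which $P_j\cap T_j$
acts trivially. Let $M$ be the direct sum of these factors. The group
$B=P_j\cap T_{j+1}$ has abelian image in $\Aut(M)$. Applying
Lemma~\ref{lemma:halving} $s$ times, we get a $\Gamma$-module $M_s$ with
$\ell(M_s)\le 2^{-s}v$, such that a subgroup of $B$ of depth at most $4/\delta$
on $M_s$ has depth at most $q$ on~$M$.

Let $u$ be the restriction to $\Gamma$ of the optimal filtration of
$\Gamma\ltimes M_s$. Then
\[
\Phi(u)\ge V(\Gamma\ltimes M_s)-\ell(M_s)\ge V(\Gamma)-2^{-s}v.
\]
Put $Q=\{u>\delta/2\}$. This is a normal subgroup of~$\Gamma$. Its depth on
$M_s$ is at most $4/\delta$, because the weights of $\Gamma\ltimes M_s$ lie in
$[0,2]$. Lemma~\ref{lemma:convexity} gives
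\[
\ell(T_k:T_k\cap Q)\le 8\delta^{-2}2^{-s}v.
\]
Put $P_{j+1}=P_j\cap Q$. Then $P_{j+1}\cap T_{j+1}=B\cap Q$ has depth at most
$q$ on~$M$, and thus at most $q^{j+1}$ on~$N$. This completes the construction.

The group $P=P_k\subset T_k$ has depth at most $r(\varepsilon)=q^k$ on~$N$.
By \eqref{eq:Lipschitz} and~\eqref{eq:tail} one has
$V(P)\ge V(\Gamma)-\varepsilon v$.
\end{proof}

\begin{lemma}\label{lemma:split}
For every $\alpha\in(0,1]$ there is $\beta\in(0,1/2]$ with the following
property. Let $\Gamma$ be a $p$-group, let $N$ be a $\Gamma$-module, and let
$v>0$. Suppose that $V(\Gamma\ltimes N)\le v$ and $\ell(N)\ge\alpha v$. Then
there is a subgroup $\Gamma_1\subset\Gamma$ with
\[
\ell(\Gamma:\Gamma_1)\le v,\qquad V(\Gamma_1)\le(1-\beta)v.
\]
\end{lemma}
\begin{proof}
Put $r=r(\alpha/2)$ and $\beta=\alpha/(24r+2)$. Note that $V(\Gamma)\le v$ and
$\ell(N)\le v$. Assume that $V(\Gamma_1)>(1-\beta)v$ for every subgroup with
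$\ell(\Gamma:\Gamma_1)\le v$.

Let $Q$ be a normal subgroup of $\Gamma$ of depth at most $2$ on a subquotient
$M$ of the module~$N$. We claim that the orbits of $Q$ on $M$ have length at
most $p^{3\beta v}$. Take $x\in M$, and let $\Gamma_1$ be the stabilizer of its
image in $M/[M,Q]$. Then $Q\subset\Gamma_1$ and $\ell(\Gamma:\Gamma_1)\le v$.
Since $Q$ acts trivially on $[M,Q]$, the map $g\mapsto gx-x$ is a
$\Gamma_1$-equivariant homomorphism $Q\to M$. Let $U$ be its image, so that
$x+U$ is the orbit of~$x$. The group $\Gamma_1\ltimes U$ is a section of
$\Gamma\ltimes N$. Hence Lemma~\ref{lemma:doubling} gives
$v\ge(1-\beta)v+\frac38\ell(U)$, and the claim follows.

By Lemma~\ref{lemma:bounded-depth} there is a normal subgroup
$P\subset\Gamma$ with $V(P)>(1-\beta-\alpha/2)v$, and a series of
$\Gamma$-submodules $0=N_0\subset\ldots\subset N_r=N$ with
$[N_{i+1},P]\subset N_i$. We construct normal subgroups
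$P=Q_0\supset\ldots\supset Q_r$ of $\Gamma$ with
\[
\ell(P:Q_i)+\ell([N_i,Q_i])\le 12i\beta v.
\]
Given $Q_i$, note that it has depth at most $2$ on $N_{i+1}/[N_i,Q_i]$. By the
claim we may apply Lemma~\ref{lemma:quadratic} to this module with
$t=3\beta v$, and this gives~$Q_{i+1}$.

The direct product $Q_r\times\big(N/[N,Q_r]\big)$ is a section of
$\Gamma\ltimes N$. Using \eqref{eq:product} and~\eqref{eq:Lipschitz}, we obtain
\[
v\ge V(P)+\ell(N)-12r\beta v>\big(1+\alpha/2-(12r+1)\beta\big)v=v,
\]
which is absurd.
\end{proof}

\begin{lemma}\label{lemma:step}
There is an absolute constant $\beta\in(0,1/2]$ such that every non-trivial
$p$-group $G$ has a section $S$ with
\[
V(S)\le(1-\beta)V(G),\qquad \ell(S)\ge\ell(G)-97\,V(G).
\]
\end{lemma}
\begin{proof}
Let $\beta$ be given by Lemma~\ref{lemma:split} for $\alpha=1/192$. Put
$v=V(G)\ge 1$. Define normal subgroups $1=T_0\subset T_1\subset\ldots$ of $G$
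by letting $T_{i+1}/T_i\subset G/T_i$ be the subgroup provided by
Corollary~\ref{corollary:bottom}. Then $\ell(T_i)\le 2iv$. If
$V(G/T_i)\le v/2$ for some $i\le 23$, we take $S=G/T_i$.

Otherwise, the group $T=T_{24}$ satisfies $2v\le\ell(T)\le 48v$ and has derived
length at most~$48$. Its abelian subgroups have order at most~$p^v$, so
$b(T)\ge p^{v/4}$ by Theorem~\ref{theorem:IP}. By
Lemma~\ref{lemma:polarization} there is a subgroup $H\subset G$ with
\[
\ell(G:H)\le 48v,\qquad \ell(T:T\cap H)\ge v/4.
\]
The number $\ell(T:T\cap H)$ is the sum of the numbers
$\ell\big(D:(D\cap H)D'\big)$ over the terms $D$ of the derived series of~$T$.
So for one of these terms the subgroup $K=(D\cap H)D'$ satisfies
$\ell(D:K)\ge v/192$.

The subgroup $K$ is normal in~$HD$, and $HK\cap D=K$. Thus
\[
HD/K=\Gamma\ltimes N,\qquad\text{where } \Gamma=HK/K,\quad N=D/K.
\]
Here $N$ is abelian, and $\ell(\Gamma)\ge\ell(H)-\ell(T)\ge\ell(G)-96v$.
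It remains to take for $S$ the subgroup $\Gamma_1$ given by
Lemma~\ref{lemma:split}.
\end{proof}

\begin{theorem}\label{theorem:metabelian}
There is an absolute constant $c>0$ such that every $p$-group $G$ has a normal
metabelian subgroup of order at least~$|G|^c$.
\end{theorem}
\begin{proof}
We show by induction on $|G|$ that $\ell(G)\le 97\,V(G)/\beta$. This is clear
for the trivial group. Otherwise the section $S$ of Lemma~\ref{lemma:step} is
smaller than~$G$, and
\[
\ell(G)\le 97\,V(G)+\frac{97}{\beta}(1-\beta)V(G)=\frac{97}{\beta}V(G).
\]
By Corollary~\ref{corollary:bottom} we can take $c=\beta/582$.
\end{proof}

\begin{corollary}\label{corollary:criterion}
Let $G$ be a $p$-group such that $b(S)\le p^k$ for every metabelian section
$S$ of~$G$.
\begin{itemize}
\item[(i)] The group $G$ has a normal abelian subgroup of index at most
$p^{16k/c}$.
\item[(ii)] If $k\ge 1$, then $G$ has an abelian subgroup of index at most
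$p^{4k(\lceil\log_2k\rceil+4)}$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $A$ be a normal abelian subgroup of $G$ of the largest order. Let
$N\supset A$ be a normal subgroup of derived length at most~$d$. The
characteristic abelian subgroup of $N$ given by
Corollary~\ref{corollary:derived-length} is normal in~$G$, so its order is at
most~$|A|$. Hence
\begin{equation}\label{eq:normal}
\ell(N:A)\le 8k(d-1).
\end{equation}
By Theorem~\ref{theorem:metabelian} applied to $G/A$, there is such a subgroup
with $d=3$ and $\ell(N:A)\ge c\,\ell(G:A)$. This proves~(i).

Let $E$ be a maximal normal abelian subgroup of $G/A$. It equals its
centralizer, and $\ell(E)\le 8k$ by~\eqref{eq:normal}. So $(G/A)/E$ acts
faithfully on $E$ with depth at most~$8k$. If a group moves each term of a
series of submodules $i$ steps down, then its commutator subgroup moves it $2i$
steps down. Therefore $(G/A)/E$ has derived length at most
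$\lceil\log_2 8k\rceil$, and $G$ has derived length at most
$\lceil\log_2k\rceil+5$. Now (ii) follows from
Corollary~\ref{corollary:derived-length}.
\end{proof}

\section{Equivariant sheaves}\label{section:sheaves}

Throughout this section $X$ is a smooth variety of dimension $n$ with
$\chi(\OO_X)\neq 0$, the numbers $m$ and $e$ are given by~\eqref{eq:m-e}, and
$G\subset\Aut(X)$ is a $p$-group. Our aim is to check the hypothesis of
Corollary~\ref{corollary:criterion}. Recall that the dimension of an
irreducible representation of a $p$-group is a power of~$p$. So a virtual
representation whose dimension is not divisible by $p^{k+1}$ has an irreducible
constituent of dimension at most~$p^k$.

\begin{lemma}\label{lemma:descent}
Let $H/K$ be a section of~$G$, and let $Y$ be an $H/K$-equivariant resolution
of singularities of $X/K$. Then there is an $H/K$-equivariant vector bundle $E$
on $Y$ with $\nu_p(\chi(Y,E))\le 2e$.
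\end{lemma}
\begin{proof}
Take a smooth $H$-equivariant birational model $\tilde X$ of $X$ on which the
quotient map is a morphism $\pi\colon\tilde X\to Y$. Since
\[
\chi(\OO_X)=\chi(\OO_{\tilde X})=\sum(-1)^i\chi(Y,R^i\pi_*\OO_{\tilde X}),
\]
there is an $H$-equivariant coherent sheaf $\mathcal F$ on $Y$ with
$\nu_p(\chi(\mathcal F))\le e$. The group $K$ acts trivially on~$Y$, so
$\mathcal F$ is a direct sum of $H$-equivariant sheaves indexed by the
$H$-orbits of irreducible characters of~$K$. Passing to a summand, we may
assume that only one orbit occurs. Let it consist of $t$ characters of
degree~$d$.

Some $H^i(Y,\mathcal F)$ contains an irreducible representation $W$ of $H$ with
$\dim W\le p^e$. The sheaf $\mathcal G=(W^\vee\otimes\mathcal F)^K$ is
$H/K$-equivariant. In any representation of $H$ our $t$ characters have equal
multiplicities. Hence for every $j$ one has
\[
h^j(Y,\mathcal G)=\dim\operatorname{Hom}_K\big(W,H^j(Y,\mathcal F)\big)
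=\frac{\dim W}{td^2}\,h^j(Y,\mathcal F).
\]
Thus $\nu_p(\chi(\mathcal G))\le 2e$. One of the terms of a finite equivariant
locally free resolution of $\mathcal G$ is the required bundle.
\end{proof}

\begin{lemma}\label{lemma:central}
Let $S$ be a section of~$G$, and let $Z\cong\mumu_p^s$, $s\ge 1$, be a central
subgroup of $S$ contained in~$S'$. Suppose that $s=1$ or $e=0$. Then the
characters by which $Z$ acts in the irreducible representations of $S$ of
dimension at most $p^{m+2e-s+1}$ generate the character group of~$Z$.
\end{lemma}
\begin{proof}
Let $\psi_1,\ldots,\psi_s$ be any basis of the character group. It is enough to
find such a representation in which $Z$ acts by a character from the coset
$\psi_s\langle\psi_1,\ldots,\psi_{s-1}\rangle$.

Write $S=H/K_0$ and $Z=K/K_0$. Take $Y$ and $E$ as in
Lemma~\ref{lemma:descent} for the section $H/K=S/Z$. Let
$\rho\colon\hat Y\to Y$ be the normalization of $Y$ in the field
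$\Bbbk(X)^{K_0}$. This is an $S$-equivariant Galois cover with group~$Z$. The
$\psi_i$-eigensheaf $L_i$ of $\rho_*\OO_{\hat Y}$ is reflexive of rank one, and
hence invertible. It is $S$-equivariant because $Z$ is central. In the
Grothendieck ring of $S$-equivariant vector bundles on $Y$ consider the class
\[
\eta=E\cdot\prod_{i=1}^{s-1}(L_i-1)^{p-1}.
\]

We have $\nu_p(\chi(\eta))\le 2e$. This is clear if $s=1$. Suppose that $e=0$,
and expand the product. In all terms except $\pm E$ the group $Z\subset S'$
acts by a non-trivial character. So their cohomology has no one-dimensional
constituents, and $\chi(\eta)\equiv\pm\chi(E)\not\equiv 0\pmod p$.

Put $x_i=c_1(L_i)$. By the Riemann--Roch theorem,
\[
\chi(\eta)=\int_Y\Theta\cdot\prod_{i=1}^{s-1}x_i^{p-1},\qquad
\Theta=\ch(E)\td(Y)\prod_{i=1}^{s-1}
\left(\frac{\exp(x_i)-1}{x_i}\right)^{p-1}.
\]
Power series whose coefficients in each degree $j$ have valuation at least
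$-j/(p-1)$ form a ring. Since $\nu_p((j+1)!)\le j/(p-1)$, this ring contains
$\exp(x)$, the series $(\exp(x)-1)/x$, and the inverse of the latter. So it
contains~$\Theta$, written in terms of Chern roots. Only the part of $\Theta$
of degree $n-(s-1)(p-1)$ contributes to the integral, and its coefficients have
valuation at least $-(m-s+1)$. Therefore, there is a monomial $\omega$ of
degree $n$ in $x_1,\ldots,x_{s-1}$ and the Chern classes of $E$ and $T_Y$ such
that
\[
\nu_p\Big(\int_Y\omega\Big)\le m+2e-s+1.
\]

For a vector bundle $F$, Grothendieck's class
$\gamma^j(F-\operatorname{rk}F)$ is an integral linear combination of exterior
powers of~$F$, and its Chern character is $c_j(F)$ plus terms of higher degree.
Replace each factor $c_j(F)$ of $\omega$ by this class. We get an
$S$-equivariant class $\xi$ with $\ch(\xi)=\omega$, because $\omega$ has top
degree. It is an integral combination of bundles on which $Z$ acts by
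characters from $\langle\psi_1,\ldots,\psi_{s-1}\rangle$. The equivariant Euler
characteristic of $L_s\cdot\xi$ is a virtual representation of $S$ of dimension
$\int_Y\omega$. One of its irreducible constituents has the required properties.
\end{proof}

\begin{corollary}\label{corollary:metabelian-sections}
For every metabelian section $S$ of $G$ one has $b(S)\le p^{m+2e}$.
\end{corollary}
\begin{proof}
Let $\theta$ be an irreducible character of $S$ with $\theta(1)>1$. Passing to
a quotient, we may assume that $\theta$ is faithful. Then the center of $S$ is
cyclic. Its subgroup $Z$ of order $p$ lies in every non-trivial normal
subgroup, and in particular in~$S'$. By Lemma~\ref{lemma:central} there is an
irreducible representation of dimension at most $p^{m+2e}$ that is non-trivial
on~$Z$, and hence faithful. By Lemma~\ref{lemma:same-degree} its dimension
is~$\theta(1)$.
\end{proof}

\section{Proofs of the main results}\label{section:proof}

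Put $C=32/c+1$, where $c$ is the constant of Theorem~\ref{theorem:metabelian}.

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:fixed-point}}]
By Corollaries~\ref{corollary:metabelian-sections}
and~\ref{corollary:criterion}(i), our group has a normal abelian subgroup $A$
of index at most $p^{16(m+2e)/c}$. By Theorem~\ref{theorem:KZ}, a subgroup of
index at most $p^{m+e}$ in $A$ fixes a point. The product of these two indices
is at most $p^{C(m+e)}$.
\end{proof}

In the rest of the section $X$ is rationally connected, and $G\subset\Bir(X)$
is a $p$-group. After a change of the birational model, $X$ is smooth and $G$
acts on it biregularly, see \cite[Lemma-Definition~3.1]{PS14}. Then
$\chi(\OO_X)=1$, so that $e=0$. An abelian subgroup of $G$ with a fixed point
embeds into $\GL_n(\Bbbk)$, and thus has at most $n$ generators. So
Theorem~\ref{theorem:KZ} gives the following.
\begin{itemize}
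\item[$(*)$] Every abelian subgroup of $G$ has a subgroup of index at most
$p^m$ with at most $n$ generators.
\end{itemize}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
By Corollaries~\ref{corollary:metabelian-sections}
and~\ref{corollary:criterion}(i) there is a normal abelian subgroup of index at
most $p^{16m/c}$. This proves~(i), and (ii) follows from~$(*)$.
\end{proof}

Using Corollary~\ref{corollary:criterion}(ii) in this argument, we get an
explicit bound.

\begin{proposition}\label{proposition:explicit}
In the notation of Theorem~\textup{\ref{theorem:main}}, suppose that $m\ge 1$.
Then $G$ has an abelian subgroup with at most $n$ generators whose index is at
most $p^{m(4\lceil\log_2m\rceil+17)}$.
\end{proposition}

It remains to treat small values of~$m$.

\begin{proof}[Proof of Propositions~\textup{\ref{proposition:m-1}}
and~\textup{\ref{proposition:threefolds}}]
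By $(*)$ we may assume that $G$ is not abelian. Let $Z\cong\mumu_p^s$ consist
of all central elements of $G$ of order dividing $p$ that lie in~$G'$. Then
$s\ge 1$. By Lemma~\ref{lemma:central} there are $s$ irreducible
representations of dimension at most $q=p^{m-s+1}$ whose sum is faithful
on~$Z$. Each of them is non-trivial on $Z\subset G'$, so that $q\ge p$ and
$s\le m$.

Representations of $p$-groups are monomial, and a $p$-group of permutations of
at most $q$ points has order at most $p^{(q-1)/(p-1)}$. So there is a normal
subgroup $A\subset G$ that acts diagonally in our $s$ representations and
satisfies
\[
\ell(G:A)\le s\cdot\frac{p^{m-s+1}-1}{p-1}.
\]
The normal subgroup $A'\subset G'$ acts trivially in these representations, so
$A'\cap Z=1$. Every non-trivial normal subgroup of $G$ meets the center
non-trivially. Hence $A$ is abelian.

If $m=1$, then $s=1$ and $[G:A]\le p$. Together with $(*)$ and
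Examples~\ref{example:Fermat} and~\ref{example:odd}, this proves
Proposition~\ref{proposition:m-1}.

Let $n=3$. For $p\ge 5$ one has $m=0$, and Theorem~\ref{theorem:main} applies.
For $p=3$ one has $m=1$, and the bound $9$ is attained in $\Cr_3(\Bbbk)$ by
Example~\ref{example:odd}. For $p=2$ one has $m=3$, and $\ell(G:A)$ is at most
$7$, $6$, or~$3$ for $s=1$, $2$, or~$3$, respectively. By $(*)$ there is an
abelian subgroup with at most three generators of index at most
$2^7\cdot 2^3=2^{10}$.
\end{proof}

\begin{thebibliography}{HPPS}

\bibitem[Bir21]{Birkar}
C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano
varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[HPPS]{HPPS}
Z.~Halasi, K.~Podoski, L.~Pyber, E.~Szab\'o, \emph{On $p$-groups with a maximal
elementary abelian normal subgroup of rank~$k$}, arXiv:2305.02037.

\bibitem[Hau19]{Haution19}
O.~Haution, \emph{Fixed point theorems involving numerical invariants},
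Compos. Math. \textbf{155} (2019), 260--288.

\bibitem[Hau26]{Haution26}
O.~Haution, \emph{Essential $p$-dimension and Chern numbers}, arXiv:2608.08877.

\bibitem[Isa76]{Isaacs76}
I.~M.~Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem[Isa08]{Isaacs08}
I.~M.~Isaacs, \emph{Finite group theory}, Amer. Math. Soc., 2008.

\bibitem[IP65]{IP}
I.~M.~Isaacs, D.~S.~Passman, \emph{A characterization of groups in terms of the
degrees of their characters}, Pacific J. Math. \textbf{15} (1965), 877--903.

\bibitem[Kem78]{Kempf}
G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108}
(1978), 299--316.

\bibitem[KZ]{KZ}
J.~Koll\'ar, Z.~Zhuang, \emph{Essential dimension of isogenies},
arXiv:2402.15362.

\bibitem[Log]{Loginov}
K.~Loginov, \emph{A note on $3$-subgroups in the space Cremona group},
arXiv:2102.04522.

\bibitem[PS14]{PS14}
Yu.~Prokhorov, C.~Shramov, \emph{Jordan property for groups of birational
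selfmaps}, Compos. Math. \textbf{150} (2014), 2054--2072.

\bibitem[PS16]{PS16}
Yu.~Prokhorov, C.~Shramov, \emph{Jordan property for Cremona groups},
Amer. J. Math. \textbf{138} (2016), 403--418.

\bibitem[PS17]{PS17}
Yu.~Prokhorov, C.~Shramov, \emph{Jordan constant for Cremona group of
rank~$3$}, Mosc. Math. J. \textbf{17} (2017), 457--509.

\bibitem[PS18]{PS18}
Yu.~Prokhorov, C.~Shramov, \emph{$p$-subgroups in the space Cremona group},
Math. Nachr. \textbf{291} (2018), 1374--1389; arXiv:1610.02990.

\bibitem[Pyb97]{Pyber}
L.~Pyber, \emph{How abelian is a finite group?}, in: The mathematics of Paul
Erd\H{o}s~I, Springer, 1997, 372--384.

\bibitem[Tho69]{Thompson}
J.~G.~Thompson, \emph{A replacement theorem for $p$-groups and a conjecture},
J.~Algebra \textbf{13} (1969), 149--151.

\bibitem[Xu]{Xu}
J.~Xu, \emph{A remark on the rank of finite $p$-groups of birational
automorphisms}, arXiv:1912.10865.

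\end{thebibliography}

\end{document}
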